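# Blowups of Projective Space: Entropy and Primitivity

Claude

*Autonomous unpublished manuscript*

**§0. Introduction.** Let $k\ge3$, and consider a sequence of complex projective manifolds
$$X=X_r\to X_{r-1}\to\cdots\to X_0={\bf P}^k\tag{0.1}$$
in which each arrow blows up a smooth subvariety. We call $X$ a *blowup of* ${\bf P}^k$. In 2011 Bedford asked whether a blowup of ${\bf P}^3$ can have an automorphism of positive entropy (see [T1], [OT, Question 1.3] and [Le, Question 1]). The same question for larger $k$ is studied in [BC] and [T2].

For $k=2$ there are many such automorphisms ([BK1,2], [Mc], [Bl]). In higher dimension the analogous constructions give pseudo-automorphisms ([BK3], [Bl]), and the results on automorphisms have been negative. Bayraktar and Cantat [BC] proved that the entropy vanishes if all centers have dimension less than $(k-2)/2$. Truong [T1–3] proved that it vanishes for many other choices of centers, and suggested that the answer to Bedford's question is no. Lesieutre [Le] showed that an automorphism of positive entropy of a blowup of ${\bf P}^3$ would have to preserve a rational fibration, and left the existence open. We show that the answer is yes.

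**Theorem 0.1.** *There are 13 lines in ${\bf P}^3$ whose successive blowup has an automorphism of entropy $\log\lambda$, where $\lambda=1.17628\ldots$ is Lehmer's number. More generally, if $f$ is any automorphism of positive entropy of a rational surface, then $f\times{\rm id}_{{\bf P}^1}$ is birationally conjugate to an automorphism of a blowup of ${\bf P}^3$ with the same entropy.*

We start from the method of Bedford and Kim [BK3], which is to blow up the orbits of the exceptional hypersurfaces of a birational map and then to read its growth from the action on $Pic$. In the plane this can produce automorphisms. It is well known that their products give automorphisms of blowups of ${\bf P}^2\times{\bf P}^1$ or $({\bf P}^2)^n$ (see [T1], [Le]). The new step is to pass from these spaces to ${\bf P}^k$. We find birational maps to ${\bf P}^k$ which are resolved by blowing up invariant sets only, and whose exceptional hypersurfaces can then be blown down smoothly, one at a time. These hypersurfaces need not be invariant. For $k=3$ a classical projection suffices, and a longer construction works in every dimension.

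**Theorem 0.2.** *For each $k\ge3$ there is a blowup $X$ of ${\bf P}^k$ such that ${\rm Aut}(X)$ contains a direct product of $\lfloor k/2\rfloor$ nonabelian free groups, in which every element other than the identity has positive entropy.*

Following Zhang [Z], an automorphism $F$ of $X$ is *imprimitive* if there are a dominant rational map $\pi:X\dashrightarrow B$ with $0<\dim B<\dim X$ and a birational map $g$ of $B$ such that $\pi\circ F=g\circ\pi$. Otherwise it is *primitive*. Primitive automorphisms of positive entropy on rational manifolds were obtained by quotient constructions in [OT] for dimension 3, and in [O] for even dimensions. By [Le] they do not occur on blowups of ${\bf P}^3$. In even dimensions they do occur on blowups.

**Theorem 0.3.** *For each even $k=2n\ge4$ there is a blowup of ${\bf P}^k$ with a primitive automorphism $F$ of positive entropy. Its dynamical degrees are $\delta_\ell(F)=\mu^{\min(\ell,k-\ell)}$ for some $\mu>1$, so $\delta_n(F)$ exceeds all the others.*

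In these examples the iterate $F^n$ is imprimitive. We do not decide whether an automorphism of positive entropy of a space (0.1) can have all its iterates primitive, or whether primitive examples exist for odd $k\ge5$.

Theorem 0.1 is proved in §2. In §3 and §4 we prepare the spaces and the maps which are combined in §5 to prove Theorem 0.2. Theorem 0.3 is proved in §6.

**§1. Blowups.** We begin with terminology and the known results that will be needed. A *tower* $T\to W$ is a finite composition of blowups along smooth centers of codimension at least 2. It is *supported on* a closed set $A\subset W$ if all the centers lie over $A$. In that case it is the blowup of a single closed subscheme with support in $A$ ([St, Tag 080B]). Every automorphism of $W$ which preserves this subscheme lifts to $T$.

For an automorphism $f$ of a projective manifold, $\delta_\ell(f)$ is the spectral radius of $f^*$ on $H^{\ell,\ell}$. These numbers are invariant under birational conjugacy [DS], and the entropy of $f$ is $\max_\ell\log\delta_\ell(f)$ ([G], [Y]). If $f$ is an automorphism of positive entropy of a rational surface $S$, then:

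* (S1) There is a tower $S\to{\bf P}^2$ ([N]; see also [C]).
* (S2) The saddle periodic points of $f$ are Zariski dense. In fact they equidistribute to a measure which gives no mass to curves ([Du], [C]).
* (S3) No iterate of $f$ preserves a rational fibration over a curve ([C], [DN]).

We will need to know when towers can be performed in either order. Let $W=W_1\times\cdots\times W_n$ be a product of manifolds. A *block* consists of a set of indices $I$, closed sets $A_i\subset W_i$ for $i\in I$, and a tower $T\to\prod_{i\in I}W_i$ supported on $\prod_{i\in I}A_i$. Taking the product with the remaining factors, we regard it as a tower over $W$. Two blocks are *independent* if either $I\cap I'=\emptyset$, or $A_i\cap A_i'=\emptyset$ for some $i\in I\cap I'$. For a finite family ${\cal B}$ of blocks, we write $W_{\cal B}$ for their fiber product over $W$.

**Lemma 1.1.** *If the blocks of ${\cal B}$ are pairwise independent and ${\cal B}'\subset{\cal B}$, then $W_{\cal B}\to W_{{\cal B}'}$ is a tower of manifolds. In particular, two towers with disjoint supports can be performed in either order.*

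*Proof.* We add one block at a time, and within that block one blowup at a time. Let $z\in W$. A block is trivial near $z$ unless $z_i\in A_i$ for all $i\in I$. By independence, the blocks with this property have disjoint index sets. Thus over a neighborhood of $z$ the fiber product is an open subset of a direct product $T_1\times\cdots\times T_s\times W'$, where $W'$ is the product of the unused factors. Blowing up a smooth center $Z\subset T_1$ amounts to blowing up its preimage $Z\times T_2\times\cdots\times T_s\times W'$, which is smooth. $\square$

For a vector bundle ${\cal V}$ of rank $m+1$ on a manifold $B$, we let ${\bf P}({\cal V})$ be the bundle of one-dimensional quotients. A local basis of ${\cal V}$ then gives homogeneous coordinates on the fibers. Projection from a linear subspace of codimension 2 gives the identification
$$Bl_{{\bf P}^{m-1}}{\bf P}^{m+1}={\bf P}\big({\cal O}(1)\oplus{\cal O}^m\big)\to{\bf P}^1.\tag{1.1}$$
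The fibers are the hyperplanes containing ${\bf P}^{m-1}$, and the exceptional divisor consists of the quotients which vanish on ${\cal O}(1)$.

Let $D\subset B$ be a smooth divisor, and let $\sigma$ be a section of ${\bf P}({\cal V})$ over $D$, given by a quotient ${\cal V}|_D\to L$. The vector bundle ${\cal V}'=\ker({\cal V}\to L)$ is the *elementary transform* of ${\cal V}$ at $\sigma$. The next lemma is classical (see [Ma]).

**Lemma 1.2.** *The blowup of ${\bf P}({\cal V})$ along $\sigma$ is also the blowup of ${\bf P}({\cal V}')$ along a bundle of hyperplanes $\Pi\subset{\bf P}({\cal V}')|_D$. The strict transform of ${\bf P}({\cal V})|_D$ is mapped to $\Pi$.*

*Proof.* Let $t$ be a local equation for $D$, and choose a basis with $\sigma=\{t=y_1=\cdots=y_m=0\}$. Then $y_0'=ty_0$ and $y_i'=y_i$, $i\ge1$, form a basis of ${\cal V}'$. The birational map between the two bundles and its inverse are
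$$y'=[ty_0:y_1:\cdots:y_m],\qquad y=[y_0':ty_1':\cdots:ty_m'].$$
Their base ideals define $\sigma$ and $\Pi=\{t=y_0'=0\}$, respectively. The graph is the blowup of either base ideal. $\square$

**§2. Dimension Three.** Let $p_1\ne p_2$ be points of ${\bf P}^2$, and choose coordinates $[u:v:w]$ with $p_1=[1:0:0]$ and $p_2=[0:1:0]$. Let $t$ be the affine coordinate on ${\bf P}^1$. We project the Segre threefold ${\bf P}^2\times{\bf P}^1\subset{\bf P}^5$ from the two points $(p_1,0)$ and $(p_2,\infty)$:
$$\psi([u:v:w],t)=[z_0:z_1:z_2:z_3]=[tu:tw:w:v].\tag{2.1}$$
The inverse is given by $[u:v:w]=[z_0z_2:z_1z_3:z_1z_2]$ and $t=z_1/z_2$. The hypersurfaces $\{w=0\}$, $\{t=0\}$ and $\{t=\infty\}$ are exceptional, and their images are the lines
$$L_0=\{z_1=z_2=0\},\qquad L_1=\{z_0=z_1=0\},\qquad L_2=\{z_2=z_3=0\}.$$
Let $Z$ be the blowup of ${\bf P}^2\times{\bf P}^1$ at $(p_1,0)$ and $(p_2,\infty)$.

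**Lemma 2.1.** *The map $\psi$ identifies $Z$ with the space obtained from ${\bf P}^3$ by blowing up $L_0$, and then the strict transforms of $L_1$ and $L_2$.*

*Proof.* We have ${\bf P}^2\times{\bf P}^1={\bf P}({\cal O}u\oplus{\cal O}v\oplus{\cal O}w)$ over ${\bf P}^1$. The elementary transform at the two points is
$${\cal V}'={\cal O}(-[0])\,u\oplus{\cal O}(-[\infty])\,v\oplus{\cal O}w.$$
By Lemma 1.2, $Z$ is the blowup of ${\bf P}({\cal V}')$ along one line in the fiber $t=0$ and one line in the fiber $t=\infty$. The sections of ${\cal V}'([\infty])\cong{\cal O}^2\oplus{\cal O}(1)$ are spanned by $tu,tw,w,v$. So by (1.1), the map (2.1) identifies ${\bf P}({\cal V}')$ with $Bl_{L_0}{\bf P}^3$. The two lines are the images of $\{t=0\}$ and $\{t=\infty\}$, which are the strict transforms of $L_1$ and $L_2$. $\square$

Now let $S\to{\bf P}^2$ be a tower supported on a finite set $Q$ which does not contain $p_1$ or $p_2$. The tower $S\times{\bf P}^1\to{\bf P}^2\times{\bf P}^1$ is supported on $Q\times{\bf P}^1$, so Lemmas 1.1 and 2.1 give towers
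$$X_S:=Bl_{(p_1,0),(p_2,\infty)}(S\times{\bf P}^1)\to Z\to{\bf P}^3.\tag{2.2}$$
If $w(q)\ne0$, then $\psi$ maps $\{q\}\times{\bf P}^1$ to a line which joins $L_1$ to $L_2$ and misses $L_0$. Thus if $S$ is obtained by blowing up $N$ distinct points outside the line $\{w=0\}$, then $X_S$ is obtained from ${\bf P}^3$ by blowing up the strict transforms of $N+3$ lines.

*Proof of Theorem 0.1.* Let $f$ be an automorphism of positive entropy of a rational surface $S$. By (S1) there is a tower $S\to{\bf P}^2$. By (S2) there are two periodic points $p_1,p_2$ outside its exceptional curves. We form $X_S$, and then we blow up the remaining points in the finite orbits of $(p_1,0)$ and $(p_2,\infty)$. By (2.2) the result is a blowup of ${\bf P}^3$. It is also the blowup of $S\times{\bf P}^1$ along a finite invariant set, so $f\times{\rm id}$ lifts to an automorphism. The lift has $\delta_1=\delta_2=\delta_1(f)$, so it has the same entropy as $f$.

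For the explicit example we use the linear fractional recurrence
$$f(x,y)=\Big(y,\frac{y+a}{x+b}\Big),\qquad a=\frac{\lambda-\lambda^3-\lambda^4}{(1+\lambda)^2},\qquad b=\frac{1-\lambda^5}{\lambda^2+\lambda^3},\tag{2.3}$$
where $\lambda$ is the largest real root of $x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$. The exceptional line $\{y=-a\}$ is mapped to $q_0=(-a,0)$. It is shown in [BK1,2] that the orbit $q_j=f^j(q_0)$ ends at the point of indeterminacy $q_7=(-b,-a)$. It is also shown there that $f$ becomes an automorphism with $\delta_1(f)=\lambda$ when we blow up $q_0,\dots,q_7$ and the points at infinity of the two coordinate axes.

We have $q_j=(x_j,x_{j+1})$, where
$$(x_0,\dots,x_8)\approx(0.499,\ 0,\ -5.965,\ 15.549,\ -2.359,\ -0.189,\ 0.248,\ 0.416,\ 0.499).$$
So the ten points are distinct, and none lies on the line $\{x=y\}$. This line contains the two fixed points $p_i=(r_i,r_i)$, where
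$$r_1=\frac{\lambda^3}{1+\lambda}\approx0.748,\qquad r_2=\frac{\lambda^3+\lambda^2-1}{\lambda^2+\lambda^3}\approx0.668$$
are the roots of $r(r+b)=r+a$. It follows that $X_S$ is the blowup of ${\bf P}^3$ along 13 lines, and that $f\times{\rm id}$ lifts to an automorphism $F$ of $X_S$ with entropy $\log\lambda$. $\square$

The growth in this example can be seen directly on $Pic(X_S)$. Let $h$ and $h'$ be the hyperplane classes of ${\bf P}^2$ and ${\bf P}^1$, and let $e_1,e_2$ be the exceptional divisors over the two points. The hyperplane class of ${\bf P}^3$ is $H=h+h'-e_1-e_2$, and $F^*$ fixes $h'$, $e_1$ and $e_2$. Therefore $(F^j)^*H\cdot H^2=2\deg(f^j)-1$. In particular, $F$ is induced by a cubic birational map of ${\bf P}^3$.

**§3. Projective Bundles.** We give two extensions of Lemma 2.1. Let $P\to{\bf P}^1$ be a ${\bf P}^m$-bundle, $m\ge2$. We say that an irreducible, locally closed set $\Theta\subset P$ is *spanning* if its intersection with a general fiber spans that fiber. A dense open subset of a spanning set is again spanning.

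**Lemma 3.1.** *If $\Theta$ is spanning, there are points $\theta_1,\dots,\theta_r\in\Theta$ and a tower*
$$\psi:Bl_{\theta_1,\dots,\theta_r}P\to{\bf P}^{m+1}.$$
*Each $\theta_i$ may be chosen freely in a dense open subset of $\Theta$ which depends on the earlier choices. The map $\psi$ is a local isomorphism at a general point of $\Theta$, and the images of these general points span ${\bf P}^{m+1}$.*

*Proof.* Write $P={\bf P}({\cal V})$ with ${\cal V}=\bigoplus{\cal O}(a_i)$ and $a_0\ge\cdots\ge a_m$. Since $\Theta$ is spanning, the quotient defined by a general $\theta\in\Theta$ is nonzero on ${\cal O}(a_0)$. The bundles ${\cal O}(a_0-a_i)$ are globally generated, so we may change the splitting to make this quotient vanish on the other summands. The elementary transform at $\theta$ therefore replaces $a_0$ by $a_0-1$ and leaves the other degrees unchanged.

We remove the fiber through $\theta$ from $\Theta$, regard what remains as a spanning set in the new bundle, and repeat. Each step lowers one of the largest degrees by 1. After finitely many steps all the degrees are equal, and after $m$ more steps they are $(a,a-1,\dots,a-1)$. The last projective bundle is then (1.1).

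The points $\theta_i$ lie in distinct fibers. So by Lemma 1.2, $Bl_{\theta_1,\dots,\theta_r}P$ is the blowup of (1.1) along $r$ disjoint linear spaces. The resulting tower $\psi$ is a local isomorphism outside finitely many fibers and one bundle of hyperplanes, and these do not contain $\Theta$. Finally, general fibers are mapped linearly onto distinct hyperplanes of ${\bf P}^{m+1}$, each of which is spanned by images of general points of $\Theta$. $\square$

From now on $W$ denotes the blowup of ${\bf P}^2$ at a point $p$, with exceptional curve $E$. We let $\rho:W\to{\bf P}^1$ be the ruling by lines through $p$.

**Lemma 3.2.** *Let $m\ge2$ and $o\in{\bf P}^m$. There are a ${\bf P}^{m+1}$-bundle $P\to{\bf P}^1$ and towers*
$${\bf P}^m\times W\longleftarrow T\longrightarrow P,$$
*commuting with the projections to ${\bf P}^1$, with the following properties.*

*(i) The first tower is supported on $\{o\}\times E$.*

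*(ii) For $x\in W-E$, the second tower maps ${\bf P}^m\times\{x\}$ linearly onto a hyperplane in the fiber of $P$ over $\rho(x)$. Distinct points of a fiber of $\rho$ give distinct hyperplanes.*

*(iii) For $x\in W-E$, the second tower is a local isomorphism at all points of ${\bf P}^m\times\{x\}$ outside one hyperplane.*

*Proof.* We use affine coordinates $x=(x_1,x_2)$ centered at $p$ and $y=(y_1,\dots,y_m)$ centered at $o$. With $e_1,\dots,e_m$ the standard basis of ${\bf C}^m$, we set
$$\gamma(x)=\sum_{j=1}^{m-1}v_j(x),\qquad v_j(x)=x_1^j\,e_j+x_2^j\,e_{j+1}.\tag{3.1}$$
For every $\xi\in{\bf C}^2-\{0\}$ the vectors $v_1(\xi),\dots,v_{m-1}(\xi)$ are linearly independent. Indeed, their first $m-1$ coordinates form an invertible triangular matrix if $\xi_1\ne0$, and their last $m-1$ coordinates do so if $\xi_2\ne0$.

Let ${\cal V}_0$ be the trivial bundle on $W$ with basis $1,y_1,\dots,y_m$, so that ${\bf P}({\cal V}_0)={\bf P}^m\times W$. Its sections are functions $\varphi(x,y)$ which are affine in $y$. For $0\le j\le m$, let ${\cal V}_j\subset{\cal V}_0$ consist of the sections for which $\varphi(x,\gamma(x))$ vanishes to order at least $j$ along $E$. This imposes no condition away from $E$. If $t$ is a local equation of $E$, then ${\cal V}_j$ has the local basis
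$$t^j,\quad y_1-\gamma_1(x),\quad\dots,\quad y_m-\gamma_m(x).\tag{3.2}$$
Put $P_j={\bf P}({\cal V}_j)$. Then ${\cal V}_{j+1}$ is the elementary transform of ${\cal V}_j$ at a section $\sigma_j\subset P_j|_E$, which is $[1:0:\cdots:0]$ in the coordinates (3.2). For $j\ge1$, the bundle of hyperplanes $\Pi_j\subset P_j|_E$ of Lemma 1.2 is given by the vanishing of the first coordinate. Thus $\sigma_j\cap\Pi_j=\emptyset$. We set $\Pi_0=\emptyset$.

We construct inductively a tower $T_j\to P_j$ supported on $\Pi_j$, starting with $T_0=P_0$. Since $\sigma_j$ misses $\Pi_j$, we may regard it as a curve in $T_j$, and we let $T_{j+1}$ be the blowup of $T_j$ along this curve. By Lemmas 1.1 and 1.2 we have towers
$$T_{j+1}\to Bl_{\sigma_j}P_j=Bl_{\Pi_{j+1}}P_{j+1}\to P_{j+1}.$$
The first is supported on $\Pi_j$, which lies in the strict transform of $P_j|_E$ and so is mapped into $\Pi_{j+1}$. Hence the composition is supported on $\Pi_{j+1}$, as required. We put $T=T_m$. All the curves $\sigma_j$ lie over $\{o\}\times E$, because $\gamma(0)=0$. This gives (i).

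It remains to blow down $P_m$. On the fiber $\ell$ of $\rho$ parametrized by $x=t\xi$, we have an exact sequence
$$0\to{\cal V}_m|_\ell\to{\cal O}_\ell^{m+1}\to{\bf C}[t]/(t^m)\to0,$$
where the last map substitutes $y=\sum t^jv_j(\xi)$. By the independence of the $v_j(\xi)$, this map is surjective on global sections. Thus $H^1(\ell,{\cal V}_m|_\ell)=0$, and every summand of ${\cal V}_m|_\ell$ has degree at least $-1$. The summands also have degree at most 0, and their total degree is $-m$. So on every fiber we have
$${\cal V}_m|_\ell\cong{\cal O}\oplus{\cal O}(-1)^m.\tag{3.3}$$

By cohomology and base change, $\rho^*\rho_*{\cal V}_m$ is a line subbundle of ${\cal V}_m$. Over a small affine open set $U\subset{\bf P}^1$ we have $\rho^{-1}U=U\times{\bf P}^1$, this subbundle is trivial, and the quotient is ${\cal O}(-1)^m$. The extension splits because $H^1(U\times{\bf P}^1,{\cal O}(1))=0$.

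Now let $P={\bf P}(\rho_*({\cal V}_m(E)))$. It follows that the natural map $P_m\to P$ is, over each such $U$, the product of $U$ with the blowdown (1.1). Hence it is the blowup of a subbundle of codimension 2. Over $W-E$ we have $T=P_m=P_0$, so (ii) and (iii) follow from the description of (1.1). $\square$

**§4. Automorphisms Fixing a Cubic.** The centers in Lemma 3.2 depend on a jet of high order. We will preserve them by using automorphisms which agree with the identity to high order along a curve. We obtain these from the involutions studied by Blanc [Bl] (see also [Le, §2]).

Let $C\subset{\bf P}^2$ be a smooth cubic, and let $q\in C$ be a point which is not a flex. On a general line through $q$, take the involution which fixes the other two points of $C$ on that line. This defines a birational involution of ${\bf P}^2$ of degree 3. Its base points are $q$, with multiplicity 2, and the four other points of $C$ whose tangent lines pass through $q$, each with multiplicity 1. After these five points are blown up, it becomes an automorphism which fixes the strict transform of $C$ pointwise.

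We choose three such involutions $s_1,s_2,s_3$ whose base points form a set $Q$ of 15 distinct points, and we choose $p\in C-Q$. Let $S$ be the blowup of ${\bf P}^2$ at $Q\cup\{p\}$, so that $S$ is the blowup of $W$ at $Q$. We continue to write $C$ and $E$ for the corresponding curves in $W$ and in $S$, and we put $A=C+E$. Each $s_i$ fixes the eleven points which are not its own base points. So it lifts to $S$ and preserves the exceptional curves over them.

Let $E_{i0},\dots,E_{i4}$ be the exceptional curves over the base points of $s_i$, with $E_{i0}$ over the double point. Let $h$ be the class of a line, and set
$$\nu_i=2h-2E_{i0}-E_{i1}-\cdots-E_{i4}.$$
Then $s_i^*h=h+\nu_i$. It follows that for $i\ne j$
$$s_i^*\nu_i=-\nu_i,\qquad s_i^*\nu_j=\nu_j+2\nu_i,\qquad\nu_i^2=-4,\qquad\nu_i\cdot\nu_j=4.\tag{4.1}$$

**Lemma 4.1.** *For each $N$ there is a nonabelian free group $\Gamma_N\subset{\rm Aut}(S)$ which acts as the identity on the subscheme $NA$, and in which every $f\ne{\rm id}$ has $\delta_1(f)>1$.*

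*Proof.* By (4.1), the span of the $\nu_i$ has signature $(1,2)$, and the $s_i^*$ act on the associated hyperbolic plane as the reflections in the sides of an ideal triangle. Thus $\alpha=s_1s_2$ and $\beta=s_2s_3$ generate a free group $\Gamma$ of rank 2, which acts as the fundamental group of the thrice punctured sphere. Every nontrivial element is hyperbolic, except for the conjugates of nonzero powers of $\alpha$, $\beta$ and $\alpha\beta$. These exceptions have nonzero image in the abelianization. So every $f\ne{\rm id}$ in $[\Gamma,\Gamma]$ has $\delta_1(f)>1$.

Let ${\cal I}$ be the ideal sheaf of $A$, and let $G_j$ be the kernel of the action of $\Gamma$ on the subscheme $jA$. We claim that $\Gamma/G_N$ is solvable. The group $\Gamma$ fixes $C$ pointwise and acts on $E\cong{\bf P}^1$ with the fixed point $C\cap E$, so $\Gamma/G_1$ is solvable. Since $A$ is reduced, connected and projective, $G_1$ acts on the line bundle ${\cal I}/{\cal I}^2$ by constants. Let $G_1'$ be the kernel of this character. It contains $G_2$ and acts trivially on every ${\cal I}^j/{\cal I}^{j+1}$.

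For $j\ge1$, the map $g\mapsto g^*-{\rm id}$ is therefore a homomorphism from $G_1'\cap G_j$ to the additive group of derivations ${\cal O}_S\to{\cal I}^j/{\cal I}^{j+1}$. Its kernel is $G_{j+1}$. This proves the claim.

We take $\Gamma_N=G_N\cap[\Gamma,\Gamma]$. It contains a term of the derived series of $\Gamma$, so it is a nonabelian free group. $\square$

**§5. Products.** We now modify $W^n$ so that it becomes a blowup of ${\bf P}^{2n}$. Let $C^\circ=C-(Q\cup E)\subset W$. We use blocks with index set $I=\{1,\dots,i\}$, $2\le i\le n$, and with support of one of the two forms
$$\{c_1\}\times\cdots\times\{c_{i-1}\}\times E,\qquad\{c_1\}\times\cdots\times\{c_i\},\tag{5.1}$$
where the $c$'s belong to $C^\circ$. A family of such blocks is *admissible* if no point of $C^\circ$ occurs twice, either within one block or in two different blocks. The blocks of an admissible family are pairwise independent, since their first coordinates differ.

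**Lemma 5.1.** *For each $n\ge1$ there are an admissible family ${\cal B}_n$ and a tower*
$$\psi_n:Y_n:=(W^n)_{{\cal B}_n}\to{\bf P}^{2n}.$$
*The map $\psi_n$ is a local isomorphism at a general point of $C^n$, and the images of these general points span ${\bf P}^{2n}$.*

*Proof.* For $n=1$ we take the empty family and the map $W\to{\bf P}^2$. Suppose that $\psi_n$ has been constructed, and put $m=2n$. Choose a general point $c\in(C^\circ)^n$. Its coordinates are distinct and do not occur in ${\cal B}_n$. By Zariski's main theorem, $\psi_n$ is an isomorphism over a neighborhood of $o=\psi_n(c)$.

Let $T$ and $P$ be given by Lemma 3.2 for this point $o$. The towers $Y_n\times W$ and $T$ over ${\bf P}^m\times W$ have disjoint supports. Let $Y'$ be their fiber product. On one hand, $Y'$ is obtained from $W^{n+1}$ by using the blocks of ${\cal B}_n$ and one new block supported on $\{c\}\times E$. On the other hand, Lemma 1.1 gives towers
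$$Y'\to T\to P.$$

The images of the general points of $C^n$ span ${\bf P}^m$, so by Lemma 3.2(iii) the map $Y'\to P$ is a local isomorphism on a dense open subset of $C^{n+1}$. Let $\Theta\subset P$ be the image of this subset. Then $Y'\to P$ is an isomorphism over a neighborhood of $\Theta$. A general fiber of $\rho$ meets $C$ in two distinct points outside $E$. By Lemma 3.2(ii), the span of $\Theta$ in the corresponding fiber of $P$ contains two distinct hyperplanes. Thus $\Theta$ is spanning.

We apply Lemma 3.1 to $\Theta$. We choose each $\theta_i$ so that its $n+1$ coordinates lie in $C^\circ$, are distinct, and have not been used before. Let $Y_{n+1}$ be the blowup of $Y'$ at these points. This adds blocks of the second form in (5.1), and the family remains admissible. By Lemmas 1.1 and 3.1 we have towers
$$Y_{n+1}\to Bl_{\theta_1,\dots,\theta_r}P\to{\bf P}^{m+2}.$$
The last assertion of Lemma 3.1 gives the required properties along $C^{n+1}$. $\square$

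Let $\tau(x_1,\dots,x_n)=(x_2,\dots,x_n,x_1)$ be the cyclic shift. We enlarge ${\cal B}_n$ to the family $\widehat{\cal B}_n$ which consists of

* the translates $\tau^j\beta$, for $\beta\in{\cal B}_n$ and $0\le j<n$;
* for each index $i$, the block with $I=\{i\}$ given by the blowup $S\to W$ of $Q$.

**Lemma 5.2.** *The blocks of $\widehat{\cal B}_n$ are pairwise independent.*

*Proof.* Since $Q$ is disjoint from $C^\circ\cup E$, we need only compare two translates $\tau^j\beta$ and $\tau^{j'}\beta'$. Suppose they are not independent. Then they have a common index, and their supporting sets meet at every common index $i$. If one of these sets is a point of $C^\circ$, the other is the same point. Admissibility then gives $\beta=\beta'$ and $j=j'$. If both sets are $E$, then by (5.1) the index $i-1$ (mod $n$) is also common, and both sets at that index are points. So we are again in the previous case. $\square$

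**Theorem 5.3.** *For each $n\ge1$ there is a manifold $X$ which is a tower over both ${\bf P}^{2n}$ and $S^n$, and to which $\tau$ and $(\Gamma_N)^n$ lift for all large $N$. There is also a manifold which is a tower over both ${\bf P}^{2n+1}$ and $S^n\times{\bf P}^1$, and to which $(\Gamma_N)^n\times\{{\rm id}\}$ lifts for all large $N$.*

*Proof.* Let $X=(W^n)_{\widehat{\cal B}_n}$. By Lemmas 1.1 and 5.2, $X$ is a tower over $Y_n$ and over $S^n$. By Lemma 5.1 it is therefore a tower over ${\bf P}^{2n}$. The shift $\tau$ permutes the blocks, so it lifts to $X$.

We may also describe $X$ as the fiber product over $S^n$ of the pullbacks of the blocks $\tau^j\beta$. Each pullback is a tower over $S^I$ supported on a subset of $A^I$. It is thus the blowup of a subscheme which is contained in $(NA)^I$ for large $N$. We take $N$ large enough for all the blocks. If $g_1,\dots,g_n\in\Gamma_N$, then $(g_i)_{i\in I}$ is the identity on $(NA)^I$, so it lifts to the block. Hence $g_1\times\cdots\times g_n$ lifts to the fiber product $X$.

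For odd dimension we start with the tower $Y_n\times{\bf P}^1\to{\bf P}^{2n}\times{\bf P}^1$. Let $\Theta$ be the product of ${\bf P}^1$ with the image of a dense open subset of $C^n$ on which $\psi_n$ is a local isomorphism. By Lemma 5.1 this is a spanning set in the trivial bundle over ${\bf P}^1$. By Lemmas 3.1 and 1.1, blowing up finitely many points of $(C^\circ)^n\times{\bf P}^1$ turns $Y_n\times{\bf P}^1$ into a blowup of ${\bf P}^{2n+1}$.

We choose these points with distinct, previously unused coordinates in $C^\circ$. As blocks on $W^n\times{\bf P}^1$, they are then independent of each other and of $\widehat{\cal B}_n$. The fiber product of all these blocks is a tower over both ${\bf P}^{2n+1}$ and $S^n\times{\bf P}^1$. The new points are fixed by $(\Gamma_N)^n\times\{{\rm id}\}$, so this group lifts as before. $\square$

*Proof of Theorem 0.2.* We apply Theorem 5.3 with $n=\lfloor k/2\rfloor$. By the Künneth formula and birational invariance, the lift of $(g_1,\dots,g_n)\in(\Gamma_N)^n$ has $\delta_1=\max_i\delta_1(g_i)$. By Lemma 4.1 this exceeds 1 unless every $g_i$ is the identity. $\square$

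**§6. Primitive Maps.** Let $n\ge2$, let $N\ge2$ be as in Theorem 5.3, and fix $f\ne{\rm id}$ in $\Gamma_N$. The $n$-step recurrence $x_{j+n}=f(x_j)$ on $S$ defines the map
$$F(x_1,\dots,x_n)=(x_2,\dots,x_n,f(x_1)).\tag{6.1}$$
By Theorem 5.3, $F$ lifts to an automorphism of a blowup of ${\bf P}^{2n}$. Since $F^n=f\times\cdots\times f$, the Künneth formula gives
$$\delta_\ell(F)=\mu^{\min(\ell,2n-\ell)},\qquad\mu=\delta_1(f)^{1/n}>1.$$
Primitivity is a birational property, so to prove Theorem 0.3 it remains to show that $F$ is primitive on $S^n$.

**Lemma 6.1.** *Let $\omega$ be a nonzero rational 1-form or vector field on $S$. If $(f^r)^*\omega=\kappa\,\omega$ for some $r\ge1$ and $\kappa\in{\bf C}$, then $\kappa=1$.*

*Proof.* Let $c\in C$. Since $N\ge2$, the map $f^r$ fixes $c$, and its differential there is the identity. Near $c$ write $\omega=\eta/\varphi$, with $\eta$ and the function $\varphi$ holomorphic. Then
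$$\varphi\cdot(f^r)^*\eta=\kappa\,(\varphi\circ f^r)\cdot\eta.$$
Pulling back by $f^r$ does not change the terms of lowest order at $c$ in $\eta$ or $\varphi$. Comparing these terms gives $\kappa=1$. $\square$

**Theorem 6.2.** *The map (6.1) is primitive.*

*Proof.* Suppose that $\pi:S^n\dashrightarrow B$ is dominant and that $\pi\circ F=g\circ\pi$ with $g$ birational. Let $U$ be a dense Zariski open set on which $\pi$ is a submersion, and let ${\cal D}=\ker d\pi$ on $U$. For each $j$, the differential of $F^j$ preserves ${\cal D}$ generically, and hence at all points of $U\cap F^{-j}U$. Write the tangent bundle of $S^n$ as ${\cal T}_1\oplus\cdots\oplus{\cal T}_n$, with projections ${\rm pr}_i$. We first show that
$${\rm pr}_1({\cal D})\subset{\cal D}.\tag{6.2}$$

Consider a slice $\Sigma=S\times\{(x_2,\dots,x_n)\}$ which meets $U$, where the $x_i$ are saddle periodic points of $f$. By (S2), the union of these slices is Zariski dense. Since (6.2) is a closed condition on $U$, it suffices to verify it at the general point of each slice. Let $r$ be a common period of the $x_i$. Then $F^{nr}$ preserves $\Sigma$ and acts on it as $f^r$.

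Let $K={\bf C}(S)$. The rational sections along $\Sigma$ of the tangent bundle of $S^n$ form a $K$-vector space $M_1\oplus M_2$. Here $M_1$ is the 2-dimensional space of rational vector fields on $S$, and
$$M_2=K\otimes_{\bf C}\big(T_{x_2}S\oplus\cdots\oplus T_{x_n}S\big).$$
Pullback by $F^{nr}$ is a semilinear bijection $\Phi$ which preserves both summands, and ${\cal D}$ defines an invariant subspace $M$. The two projections give an isomorphism
$${\rm pr}_1(M)/(M\cap M_1)\ \cong\ {\rm pr}_{M_2}(M)/(M\cap M_2)\tag{6.3}$$
which commutes with $\Phi$.

Since the $x_i$ are saddles, $M_2$ is a direct sum of lines $Ke$ with $\Phi e=\kappa e$, where $\kappa\in{\bf C}^*$ and $|\kappa|\ne1$. These lines are simple modules for the action of $K$ and $\Phi^{\pm1}$. So every invariant subquotient of $M_2$ is isomorphic to a direct sum of some of them.

If (6.3) is nonzero, one of these lines is therefore a subquotient of $M_1$. Since $\dim_KM_1=2$, it is a subspace or a quotient of $M_1$. In the first case we obtain a nonzero rational vector field $\omega$ with $(f^r)^*\omega=\kappa\omega$. In the second case the quotient map $M_1\to Ke\cong K$ is a nonzero rational 1-form $\omega$ with $(f^r)^*\omega=\kappa^{-1}\omega$. Both contradict Lemma 6.1. Thus (6.3) is zero, which proves (6.2).

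The map $F$ permutes the ${\cal T}_i$ cyclically, so (6.2) holds for every ${\rm pr}_i$. Hence ${\cal D}=\bigoplus_i({\cal D}\cap{\cal T}_i)$, and the summands are subbundles on $U$ of a common rank $d\in\{0,1,2\}$.

Suppose that $d=1$, and take a slice $\Sigma$ as above. Then $\pi|_\Sigma$ has rank 1, and its fibers are tangent to the $f^r$-invariant line field ${\cal D}\cap{\cal T}_1$. The rational functions on $S$ annihilated by this line field form an $f^r$-invariant field of transcendence degree 1. So $f^r$ preserves a rational fibration over a curve, contrary to (S3).

Therefore $d=0$ or $d=2$, which means that $\dim B=2n$ or $\dim B=0$. This proves Theorem 6.2, and with it Theorem 0.3. $\square$

## References

[BC] T. Bayraktar and S. Cantat, Constraints on automorphism groups of higher dimensional manifolds, J. Math. Anal. Appl. 405 (2013), 209–213.

[BK1] E. Bedford and K. Kim, Periodicities in linear fractional recurrences: degree growth of birational surface maps, Michigan Math. J. 54 (2006), 647–670.

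[BK2] E. Bedford and K. Kim, Dynamics of rational surface automorphisms: linear fractional recurrences, J. Geom. Anal. 19 (2009), 553–583.

[BK3] E. Bedford and K. Kim, Linear fractional recurrences: periodicities and integrability, arXiv preprint, October 2009.

[Bl] J. Blanc, Dynamical degrees of (pseudo)-automorphisms fixing cubic hypersurfaces, Indiana Univ. Math. J. 62 (2013), 1143–1164.

[C] S. Cantat, Dynamics of automorphisms of compact complex surfaces, in *Frontiers in Complex Dynamics*, Princeton Univ. Press, 2014, 463–514.

[DN] T.-C. Dinh and V.-A. Nguyên, Comparison of dynamical degrees for semi-conjugate meromorphic maps, Comment. Math. Helv. 86 (2011), 817–840.

[DS] T.-C. Dinh and N. Sibony, Une borne supérieure pour l'entropie topologique d'une application rationnelle, Ann. of Math. 161 (2005), 1637–1644.

[Du] R. Dujardin, Laminar currents and birational dynamics, Duke Math. J. 131 (2006), 219–247.

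[G] M. Gromov, On the entropy of holomorphic maps, Enseign. Math. 49 (2003), 217–235.

[Le] J. Lesieutre, Some constraints on positive entropy automorphisms of smooth threefolds, Ann. Sci. Éc. Norm. Supér. 51 (2018); arXiv:1503.07834.

[Ma] M. Maruyama, Elementary transformations in the theory of algebraic vector bundles, Lecture Notes in Math. 961, Springer, 1982, 241–266.

[Mc] C. T. McMullen, Dynamics on blowups of the projective plane, Publ. Math. Inst. Hautes Études Sci. 105 (2007), 49–89.

[N] M. Nagata, On rational surfaces I, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 32 (1960), 351–370.

[O] K. Oguiso, Pisot units, Salem numbers, and higher dimensional projective manifolds with primitive automorphisms of positive entropy, Int. Math. Res. Not. (2019).

[OT] K. Oguiso and T. T. Truong, Explicit examples of rational and Calabi–Yau threefolds with primitive automorphisms of positive entropy, J. Math. Sci. Univ. Tokyo 22 (2015); arXiv:1306.1590.

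[St] The Stacks Project Authors, *The Stacks Project*.

[T1] T. T. Truong, On automorphisms of blowups of ${\bf P}^3$, arXiv:1202.4224.

[T2] T. T. Truong, On automorphisms of blowups of projective manifolds, arXiv:1301.4957.

[T3] T. T. Truong, Automorphisms of blowups of threefolds being Fano or having Picard number 1, arXiv:1501.01515.

[Y] Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987), 285–300.

[Z] D.-Q. Zhang, Dynamics of automorphisms on projective complex manifolds, J. Differential Geom. 82 (2009), 691–722.
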